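\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{asp}[thm]{Assumption}
\def\E{\mathbb{E}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\B{\mathbb{B}}
\def\cC{\mathcal{C}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\eps{\varepsilon}
\def\Tr{\operatorname{Tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Extended states on hyperbolic lattices]{Extended states in the Anderson model on hyperbolic lattices and on products with a tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Anderson model has absolutely continuous spectrum on every vertex-transitive planar tessellation of sufficiently large degree $q$. This includes the hyperbolic lattices $\{p,q\}$ for all $p\ge3$ and the standard Cayley graphs of surface groups of large genus. If the second moment of the potential is at most a small multiple of $q$, then the spectrum is almost surely purely absolutely continuous, with infinite multiplicity, in the bulk of $[-2\sqrt q,2\sqrt q]$.

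The proof cuts the graph along infinite sets and studies the resulting operator-valued Schur recursion, with estimates that are dimension-free and uniform up to the real axis. The same estimates give extended states on products of a regular tree with an infinite graph, such as the product of the $3$-regular tree with $\Z$.
\end{abstract}

\maketitle

\section{Introduction}

Nonamenable graphs have long been the main testing ground for proofs of delocalization. Absolutely continuous spectrum at weak disorder has been established on regular trees \cite{Klein,ASW,FHS,AW}, on trees of finite cone type \cite{KLW}, on Galton--Watson trees \cite{AB}, and on products of a tree with a finite graph \cite{KS,FHH,Shamis}. Each of these graphs falls into independent infinite pieces when finitely many vertices are removed. The resolvent therefore obeys a recursion whose values are scalars or matrices of a fixed size.

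This paper concerns graphs with no such finite cuts. Our main example is the Anderson model
\begin{equation}\label{eq:model}
H=A_\cG+V\qquad\text{on }\ell^2(\cG),
\end{equation}
where $V$ is an i.i.d.\ potential and $A_\cG$ is the adjacency operator of the lattice $\{p,q\}$, the tiling of the hyperbolic plane by $p$-gons meeting $q$ at each vertex. Hyperbolic lattices have been built in superconducting circuits \cite{KFH}, and numerical work predicts that extended states on them survive weak disorder \cite{CMB}. To our knowledge this had not been proved for any $\{p,q\}$. We prove it for all $p\geq3$ and all $q$ above an absolute constant. Writing $\sigma^2$ for the second moment of the potential and $m$ for the Stieltjes transform of the semicircle law, we show for $1+\sigma^2\le cq$ that
\[
\E\big|(q^{-1/2}H-z)^{-1}_{\alpha\alpha}-m(z)\big|^2\le C\,\frac{1+\sigma^2}{q}
\]
at every vertex $\alpha$, for $\Re z$ in the bulk and uniformly as $\Im z\downarrow0$. Our second example is the Kronecker sum
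\begin{equation}\label{eq:kron}
H=A_\T\otimes I+I\otimes A+V\qquad\text{on }\ell^2(\T)\otimes\ell^2(\cF),
\end{equation}
where $\T$ is a regular tree and $A$ is a bounded self-adjoint operator on a countable fiber $\cF$.

The closest earlier results concern (\ref{eq:kron}) with $\cF$ finite. Klein and Sadel \cite{KS} obtained purely absolutely continuous spectrum by a supersymmetric method, in the same energy window as ours, for disorder below a threshold depending on the fiber. Froese, Halasan and Hasler \cite{FHH} treated the smallest such product by a geometric method. Our threshold does not depend on the size of the fiber, which may be infinite. Extended states are also known on certain graphs with many cycles whose couplings are of mean-field type and whose degrees are unbounded \cite{FHSloops,Sadel}. Planar graphs of large degree are bounded perturbations of trees \cite{BGK}, but this alone does not determine their spectral type, since perturbations of arbitrarily small norm can destroy absolutely continuous spectrum.

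Our method comes from the work of Fan and Ma \cite{FM} on the random matrix $A\otimes I+I\otimes B+\Theta\otimes\Xi$. They take Schur complements in one tensor factor and regard the other as an abstract, possibly infinite-dimensional, algebra of coefficients. Fluctuations are controlled in averaged norms rather than the operator norm, and stability comes from positivity and the imaginary part of the fixed-point equation. Their estimates hold for fixed $\Im z>0$. We follow the same scheme and supply two further ingredients: a contraction that persists as $\Im z\downarrow0$, and a way to present a planar tessellation as a tree with operator coefficients.

We do not compute the threshold on $q$. Lattices of small degree, such as $\{7,3\}$ and $\{8,8\}$, are not covered, and the method says nothing about $\Z^d$.

\subsection{Proof ideas}

We partition the vertices into cells indexed by the words $x$ of a binary tree, so that edges join only equal or adjacent cells. For a tessellation the cells are infinite unions of outgoing rays. The resolvent block $G_x$ of the branch at $x$ satisfies
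\begin{equation}\label{eq:rec}
G_x=\Big(B_x-z-\sum_{i=1,2}T_{xi}G_{xi}T_{xi}^*\Big)^{-1},
\end{equation}
where $B_x,G_{x1},G_{x2}$ are independent. We compare $G_x$ with a deterministic approximate solution $M_x$ and set $D_x=G_x-M_x$.

As in \cite{FM}, two linear maps govern the comparison. The map $X\mapsto M(\sum TXT^*)M$ propagates the mean of $D$. The positive map $X\mapsto M^*(\sum TXT^*)M$ propagates its square, and $\Im M$ plays the role of a Perron--Frobenius vector for it. Three difficulties arise.
\begin{enumerate}
\item An infinite cell contains arbitrarily bad local configurations of the potential, so we cannot bound $\|D_x\|$. We take the expectation before the norm and study $\E[D_x^*(\Im G_x)^{-1}D_x]$. The expression inside the expectation is the hyperbolic weight of \cite{FHS,FHH}.
\item The positive map loses its contraction as $\Im z\downarrow0$. We recover a strict contraction by letting each branch absorb a small fraction of the centered fluctuation of the other. This needs an unweighted second moment, which the hyperbolic weight does not control. We obtain one, up to a second-order error, by perturbing one branch at a time as in multiple scattering theory \cite{Watson}.
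\item The mean does not contract. It must be found from a linear equation, as in the scalar argument of \cite{AB}. Our cells are not invariant under the symmetries of the tessellation, so this equation has infinitely many unknowns. Planarity shows that $\E D_x$ is nearly diagonal, and transitivity shows that its diagonal is nearly constant. One scalar equation remains.
\end{enumerate}

\subsection{Notation and conventions}

Hilbert spaces are separable, $\|\cdot\|$ is the vector or operator norm, and $\Im X=(X-X^*)/2i$. Scalars are identified with multiples of the identity, and $O(a)$ denotes a term of norm at most $Ca$. We write $z=E+i\eta$, and $m(z)$ is the root of $m^{-1}=-z-m$ with $\Im m>0$.

A random operator $X$ is one for which $Xu$ is measurable for every $u$, and $(\E X)u=\E[Xu]$. For a random vector we put $\|\xi\|_2=(\E\|\xi\|^2)^{1/2}$. Conditioning on $\xi$ gives a rule that we use throughout:
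\begin{equation}\label{eq:indep}
\|X\xi\|_2\le a\|\xi\|_2\qquad\text{if }\E X^*X\le a^2\text{ and }\xi\text{ is independent of }X.
\end{equation}
We say that $H$ has \emph{Lebesgue spectrum of infinite multiplicity} on an interval $J$ if its restriction to the spectral subspace of $J$ is unitarily equivalent to multiplication by $E$ on $L^2(J;\ell^2)$. In that case the spectrum contains $J$ and is purely absolutely continuous there.

\section{Model and main results}

\subsection{Anderson model on a tessellation}

A \emph{tessellation} is a simple graph embedded in the plane such that each face is a closed disc bounded by a finite cycle, the faces form a locally finite cover of the plane, and two distinct faces meet in the empty set, a vertex, or an edge.

\begin{asp}\label{asp:tess}
\begin{enumerate}[(a)]
\item $\cG$ is a tessellation of degree $q$ whose graph automorphisms act transitively on the vertices.
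\item $V$ is multiplication by i.i.d.\ real variables $(\omega_\alpha)_{\alpha\in\cG}$ with $\E\omega_\alpha^2\le\sigma^2$.
\end{enumerate}
\end{asp}

\begin{thm}\label{thm:tess}
For each $\kappa\in(0,1)$ there are $c,C>0$, depending only on $\kappa$, with the following property. Suppose Assumption \ref{asp:tess} holds and $1+\sigma^2\le cq$. Let $H$ be given by (\ref{eq:model}).
\begin{enumerate}[(a)]
\item (Resolvent entries) For every vertex $\alpha$ and all $|E|\le2-\kappa$ and $\eta\in(0,1]$,
\[\E\big|(q^{-1/2}H-z)^{-1}_{\alpha\alpha}-m(z)\big|^2\le C(1+\sigma^2)/q.\]
\item (Spectral type) Almost surely, $H$ has Lebesgue spectrum of infinite multiplicity on the interval $\{E:|E|<(2-\kappa)\sqrt q\}$.
\end{enumerate}
\end{thm}

The constants do not depend on the sizes of the faces, so one threshold on $q$ serves for all lattices $\{p,q\}$. The standard Cayley graph of the surface group of genus $g$ is $\{4g,4g\}$, so it is covered for large $g$. The potential may be discrete, unbounded, or zero.

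If $\omega_\alpha$ has a bounded density, then $A_\cG+sV$ almost surely has pure point spectrum for large $s$; see \cite{AM} and \cite[Chapter 10]{AWbook}. Both phases of the Anderson transition therefore occur on these lattices.

\subsection{Kronecker sums with a tree}

\begin{asp}\label{asp:kron}
\begin{enumerate}[(a)]
\item $\T$ is the $(K+1)$-regular tree with $K\ge2$, $\cF$ is finite or countable, and $A$ is bounded and self-adjoint on $\ell^2(\cF)$.
\item $V$ is multiplication by real variables $(\omega_{t,\alpha})_{t\in\T,\alpha\in\cF}$ with $\E\omega_{t,\alpha}^2\le\sigma^2$. The rows $(\omega_{t,\alpha})_{\alpha\in\cF}$ are i.i.d.\ over $t$, with arbitrary dependence within a row.
\end{enumerate}
\end{asp}

Using the functional calculus of $A$, define
\begin{equation}\label{eq:Gamma}
\Gamma=K^{-1/2}m\big(K^{-1/2}(z-A)\big),\qquad \Gamma_0=\big(A-z-(K+1)\Gamma\big)^{-1}.
\end{equation}

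\begin{thm}\label{thm:kron}
For each $K\ge2$ and $\kappa>0$ there are $c,C>0$, depending only on $K$ and $\kappa$, with the following property. Suppose Assumption \ref{asp:kron} holds with $0<\sigma\le c$. Let $H$ be given by (\ref{eq:kron}), and let $J=\{E:\|A-E\|<2\sqrt K-\kappa\}$.
\begin{enumerate}[(a)]
\item (Bilinear forms) For $t\in\T$, unit vectors $u,w\in\ell^2(\cF)$, $E\in J$ and $\eta\in(0,1]$,
\[\E\big|\ip{e_t\otimes u}{(H-z)^{-1}(e_t\otimes w)}-\ip u{\Gamma_0w}\big|^2\le C\sigma^2.\]
\item (Spectral type) Almost surely, the spectrum of $H$ contains $J$ and is purely absolutely continuous there. If $\cF$ is infinite, then $H$ has Lebesgue spectrum of infinite multiplicity on $J$.
\end{enumerate}
\end{thm}

For small $\kappa$, the interval $J$ is nonempty for $\T\times\Z$ with any $K\ge2$, for $\T\times\Z^d$ with $K>d^2$, and for the product of two regular trees of different degrees. We make no claim at energies where $\|A-E\|\ge2\sqrt K$.

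\section{Preliminaries}

This section collects elementary tools. Section \ref{sec:general} analyzes the recursion (\ref{eq:rec}) on abstract Hilbert spaces, and Sections \ref{sec:tess} and \ref{sec:kron} apply that analysis to the two models. We call a bounded operator \emph{strictly positive} if it is bounded below by a positive scalar.

\subsection{Weighted resolvent inequalities}

\begin{lem}\label{lem:basic}
\begin{enumerate}[(a)]
\item Let $N$ be bounded, with $\Omega=-\Im N$ strictly positive. Then $G=N^{-1}$ exists, $Y=\Im G=G\Omega G^*=G^*\Omega G$, and
\[\|Y^{-1/2}G\xi\|=\|\Omega^{-1/2}\xi\|,\qquad |\ip\zeta{G\xi}|\le\|\Omega^{-1/2}\zeta\|\,\|\Omega^{-1/2}\xi\|.\]
\item If $Y$ and $TT^*$ are strictly positive, then $\|(TYT^*)^{-1/2}T\xi\|\le\|Y^{-1/2}\xi\|$.
\item If $\Omega_1,\Omega_2$ are strictly positive and $\Omega\ge\Omega_1+\Omega_2$, then
\[\|\Omega^{-1/2}(\xi_1+\xi_2)\|^2\le\|\Omega_1^{-1/2}\xi_1\|^2+\|\Omega_2^{-1/2}\xi_2\|^2.\]
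\end{enumerate}
\end{lem}
\begin{proof}
In (a), $\Omega^{-1/2}N\Omega^{-1/2}=X-i$ with $X$ self-adjoint. Hence $G$ exists and $\|\Omega^{1/2}G\Omega^{1/2}\|\le1$, which is the inequality. The formulas for $Y$ follow from the resolvent identity, and they give $G^*Y^{-1}G=\Omega^{-1}$.

In (b), the operator $U=(TYT^*)^{-1/2}TY^{1/2}$ satisfies $UU^*=1$, so it is a contraction. Part (c) follows from (b) with $T=(I\;\;I)$ and $Y=\Omega_1\oplus\Omega_2$, since inversion reverses the operator order.
\end{proof}

\begin{lem}\label{lem:moments}
Let $Z$ be random and $Z^0$ deterministic. Suppose that $Y=\Im Z$ and $Y^0=\Im Z^0$ are strictly positive, and that $\|Z\|$ and $\|Y^{-1}\|$ have deterministic bounds. If $D=Z-Z^0$ satisfies $\E D^*Y^{-1}D\le Y^0$ and $\E DY^{-1}D^*\le Y^0$, then
\[\E Y\le3Y^0,\qquad \E Y^{-1}\le3(Y^0)^{-1}.\]
\end{lem}
\begin{proof}
Since $Y-Y^0=(D-D^*)/2i$, the triangle inequality gives $\|Y^{-1/2}(Y-Y^0)u\|_2^2\le\ip u{Y^0u}$. Expanding the square yields $\E Y+Y^0(\E Y^{-1})Y^0\le3Y^0$.
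\end{proof}

\subsection{Spectral criterion and truncation}\label{sec:trunc}

The first part of the next lemma is Klein's criterion \cite{Klein}.

\begin{lem}\label{lem:ac}
Let $H$ be a random self-adjoint operator on $\ell^2$ of a countable set, let $R=(H-z)^{-1}$, and let $J$ be a bounded open interval. Suprema below are over $E\in J$ and $\eta\in(0,1]$.
\begin{enumerate}[(a)]
\item If $\sup\E|R_{\alpha\alpha}|^2<\infty$ for every $\alpha$, then almost surely $H$ has no singular spectrum in $J$.
\item Let $R_\Lambda$ be the compression of $R$ to a finite set $\Lambda$. If $\sup\E\Tr(\Im R_\Lambda)^{-1}<\infty$, then almost surely the absolutely continuous part of $H$ has multiplicity at least $|\Lambda|$ at almost every $E\in J$.
\end{enumerate}
\end{lem}
\begin{proof}
In (a), Fatou's lemma shows that almost surely the functions $\pi^{-1}\Im R_{\alpha\alpha}(\cdot+i\eta)$ are bounded in $L^2(J)$ along some sequence $\eta\downarrow0$. As measures they converge vaguely to the spectral measure of $e_\alpha$, which therefore has an $L^2$ density on $J$.

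In (b), $\pi^{-1}\Im R_\Lambda(E+i\eta)$ converges for almost every $E$ to the density of the matrix-valued spectral measure of $\Lambda$. By Fatou's lemma, almost surely this density has rank $|\Lambda|$ for almost every $E\in J$.
\end{proof}

It suffices to prove our resolvent estimates for bounded potentials, with constants independent of the bound. Indeed, replacing each $\omega$ by $\omega\mathbf 1_{|\omega|\le n}$ preserves Assumptions \ref{asp:tess} and \ref{asp:kron}. As $n\to\infty$, the truncated operators converge to $H$ on finitely supported vectors, which form a core. Their resolvents therefore converge strongly. By Fatou's lemma, part (a) of each theorem and the hypotheses of Lemma \ref{lem:ac} pass to the limit.

\section{Analysis of an operator-valued recursion}\label{sec:general}

Let $\B$ be the set of finite words in $\{1,2\}$. It is a tree with root $\emptyset$, in which $x$ has children $x1$ and $x2$. Take Hilbert spaces $\cH_x$, self-adjoint operators $B_x$ on $\cH_x$, and operators $T_{xi}:\cH_{xi}\to\cH_x$. Define
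\begin{equation}\label{eq:block}
H=\bigoplus_{x\in\B}B_x+\sum_{y\ne\emptyset}(T_y+T_y^*)\qquad\text{on }\bigoplus_{x\in\B}\cH_x.
\end{equation}
The \emph{branch} at $x$ is the set of words beginning with $x$, and $H^x$ is the compression of $H$ to it. Let $G_x$ and $R_x$ be the compressions to $\cH_x$ of $(H^x-z)^{-1}$ and $(H-z)^{-1}$. The Schur complement formula gives (\ref{eq:rec}), and $R_\emptyset=G_\emptyset$.

\begin{asp}\label{asp:general}
Fix $E\in\mathbb R$, $\upsilon\ge1$ and $0<\lambda\le1/(2\upsilon^2)$.
\begin{enumerate}[(a)]
\item The $T_y$ are deterministic, with $\upsilon^{-1}\le T_yT_y^*\le\upsilon$. The $B_x$ are independent, and $\sup_x\|B_x\|$ has a finite deterministic bound.
\item For $\eta\in(0,1]$ there are deterministic operators $M_x$ on $\cH_x$ with $\|M_x\|\le\upsilon$ and $\Im M_x\ge\upsilon^{-1}$. They are norm-continuous in $\eta$, uniformly in $x$.
\item The defects
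\[Q_x=B_x-z-\sum_{i=1,2}T_{xi}M_{xi}T_{xi}^*-M_x^{-1}\]
satisfy $\E Q_x^*Q_x\le\lambda^2$ and $\E Q_xQ_x^*\le\lambda^2$.
\end{enumerate}
\end{asp}

Put $D_x=G_x-M_x$, $Y_x=\Im G_x$, and $\mu=\sup_x\|\E D_x\|$. Let $\eps\ge0$ be the least number such that
\begin{equation}\label{eq:eps}
\E D_x^*Y_x^{-1}D_x\le\eps^2\,\Im M_x,\qquad \E D_xY_x^{-1}D_x^*\le\eps^2\,\Im M_x\qquad\text{for all }x.
\end{equation}
We have $\|G_x\|\le\eta^{-1}$, $\|\partial_\eta G_x\|\le\eta^{-2}$ and $Y_x\ge\eta/(\|H\|+|z|)^2$. Hence $\eps$ is a finite and continuous function of $\eta\in(0,1]$.

The main result of this section reduces control of the resolvent to control of its mean.

\begin{thm}\label{thm:general}
Suppose Assumption \ref{asp:general} holds, and that for some $L\ge1$ and all $\eta\in(0,1]$,
\begin{equation}\label{eq:stab}
\eps\le1\quad\Longrightarrow\quad\mu\le L(\eps^2+\lambda).
\end{equation}
There are $\lambda_0,C>0$, depending only on $\upsilon$ and $L$, such that if $\lambda\le\lambda_0$, then for all $\eta\in(0,1]$, $x\in\B$, and unit vectors $u,w\in\cH_x$,
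\[\eps\le C\lambda,\qquad \E Y_x^{-1}\le C,\qquad \E|\ip u{D_xw}|^2\le C\lambda^2.\]
\end{thm}

Until Section \ref{sec:boot} we use only Assumption \ref{asp:general}, and constants depend only on $\upsilon$. Replacing $(H,z,M_x)$ by $(-H,-\bar z,-M_x^*)$ sends $(G_x,D_x,Q_x)$ to $(-G_x^*,-D_x^*,-Q_x^*)$. This preserves the assumption and fixes $Y_x,\Im M_x,\eps,\mu$. Each estimate below therefore has an adjoint version, and to bound $\eps$ it suffices to treat the first inequality in (\ref{eq:eps}).

\subsection{A priori estimates}

When $x$ is fixed we drop it from $G,M,D,Y,Q$. For $i=1,2$, set
\[\Delta_i=T_{xi}D_{xi}T_{xi}^*,\qquad\Omega_i=T_{xi}Y_{xi}T_{xi}^*,\qquad\Omega_i^0=T_{xi}(\Im M_{xi})T_{xi}^*,\]
\[\Xi=\Delta_1+\Delta_2-Q,\qquad\Omega=\eta+\Omega_1+\Omega_2.\]
Then $\upsilon^{-2}\le\Omega_i^0\le\upsilon^2$. The three objects $Q$, $(\Delta_1,\Omega_1)$ and $(\Delta_2,\Omega_2)$ are independent. By (\ref{eq:rec}),
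\begin{equation}\label{eq:ident}
G^{-1}=M^{-1}-\Xi,\qquad-\Im G^{-1}=\Omega,\qquad D=G\Xi M=M\Xi G.
\end{equation}
Taking imaginary parts in the definition of $Q$ gives
\begin{equation}\label{eq:ward}
-\Im M^{-1}=\eta+\Omega_1^0+\Omega_2^0+\Im Q.
\end{equation}
In particular $\Im Q$ is deterministic, so $\|\Im Q\|\le\|\E Q\|\le\lambda$.

For deterministic $\phi\in\cH_x$, Lemma \ref{lem:basic}(b) and (\ref{eq:eps}) give
\begin{equation}\label{eq:Delta}
\|\Omega_i^{-1/2}\Delta_i\phi\|_2^2\le\eps^2\ip\phi{\Omega_i^0\phi},
\end{equation}
and the same holds for $\Delta_i^*$. If $\eps\le1$, Lemma \ref{lem:moments} then yields
\begin{equation}\label{eq:apriori}
\E Y,\quad\E Y^{-1},\quad\E\Omega_i^{-1}\le C.
\end{equation}
In this case, by Cauchy--Schwarz, every square-integrable random vector $\xi\in\cH_x$ satisfies
\begin{equation}\label{eq:meanCS}
\|\E\xi\|\le\|\E Y\|^{1/2}\|Y^{-1/2}\xi\|_2\le C\|Y^{-1/2}\xi\|_2.
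\end{equation}
Taking $\xi=Du$ shows that $\mu\le C\eps$.

\begin{lem}\label{lem:mean}
Suppose $\eps\le1$.
\begin{enumerate}[(a)]
\item For every $x$,
\[\E D_x=M_x\Big(\sum_{i=1,2}T_{xi}(\E D_{xi})T_{xi}^*\Big)M_x+O(\eps^2+\lambda).\]
\item For every $y\ne\emptyset$ and every unit vector $u\in\cH_y$,
\[\E|\ip u{(R_y-G_y)u}|\le C\big(\eps^2+\|T_yM_yu\|^2+\|T_yM_y^*u\|^2\big).\]
\end{enumerate}
\end{lem}
\begin{proof}
By (\ref{eq:indep}) and (\ref{eq:apriori}), $\|\Omega_1^{-1/2}Q\phi\|_2\le C\lambda\|\phi\|$. Together with (\ref{eq:Delta}) and $\Omega\ge\Omega_i$, this gives $\|\Omega^{-1/2}\Xi\phi\|_2\le C(\eps+\lambda)\|\phi\|$, and likewise for $\Xi^*$. Lemma \ref{lem:basic}(a) and Cauchy--Schwarz imply $\|\E\,\Xi G\Xi\|\le C(\eps+\lambda)^2$. Part (a) follows by taking expectations in the identity $D=M\Xi M+M\Xi G\Xi M$.

For (b), write $y=xi$. Block inversion between the branch at $y$ and its complement gives
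\[R_y-G_y=G_yT_y^*R_xT_yG_y.\]
By the Schur complement formula, $R_x^{-1}=G_x^{-1}-\Sigma$, where $\Sigma$ is the contribution of the complement of the branch at $x$ and has $\Im\Sigma\ge0$. Thus $-\Im R_x^{-1}\ge\Omega_i$, and Lemma \ref{lem:basic}(a) gives
\[|\ip u{(R_y-G_y)u}|\le\|\Omega_i^{-1/2}T_yG_y^*u\|\,\|\Omega_i^{-1/2}T_yG_yu\|.\]
Write $G_y=D_y+M_y$. Using Lemma \ref{lem:basic}(b) for the first summand and (\ref{eq:apriori}) for the second, we get $\|\Omega_i^{-1/2}T_yG_yu\|_2\le C(\eps+\|T_yM_yu\|)$. The adjoint estimate and Cauchy--Schwarz complete the proof.
\end{proof}

\subsection{Perturbing one branch at a time}

The next lemma approximates $D_xu$ by a centered vector whose second moment is bounded with no weight.

\begin{lem}\label{lem:flat}
Suppose $\eps\le1$, and let $u\in\cH_x$ be deterministic. There is a random vector $g\in\cH_x$, depending only on the branch at $x$, such that
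\[\E g=0,\qquad\|g\|_2\le C\eps\|u\|,\qquad\|Y_x^{-1/2}(D_xu-g)\|_2\le C(\mu+\eps^2+\lambda)\|u\|.\]
\end{lem}
\begin{proof}
Take $\|u\|=1$, and set $\phi=Mu$ and $N_i=M^{-1}-\Delta_i$. By (\ref{eq:ward}),
\[-\Im N_i=\eta+\Omega_i+\Omega_{3-i}^0+\Im Q\ge\Omega_i+\tfrac12\upsilon^{-2}.\]
Hence $v_i=N_i^{-1}\Delta_i\phi$ is well defined, and it depends only on the branch at $xi$. Lemma \ref{lem:basic}(a) applied to $N_i$ gives $|\ip\zeta{v_i}|\le C\|\zeta\|\,\|\Omega_i^{-1/2}\Delta_i\phi\|$ for all $\zeta$. So $\|v_i\|_2\le C\eps$ by (\ref{eq:Delta}).

We have $G^{-1}Du=\Xi\phi$ and $G^{-1}=N_i-\Delta_{3-i}+Q$. Therefore
\[G^{-1}(Du-v_1-v_2)=\underbrace{\Delta_1v_2-Qv_2}_{\zeta_1}+\underbrace{\Delta_2v_1-Qv_1-Q\phi}_{\zeta_2}.\]
The objects $(\Delta_1,\Omega_1)$, $Q$ and $v_2$ are independent. So (\ref{eq:indep}), (\ref{eq:Delta}) and (\ref{eq:apriori}) give
\[\|\Omega_1^{-1/2}\zeta_1\|_2\le C(\eps+\lambda)\|v_2\|_2\le C(\eps^2+\lambda).\]
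In the same way, $\|\Omega_2^{-1/2}\zeta_2\|_2\le C(\eps^2+\lambda)$. Lemma \ref{lem:basic}(a,c) now yields
\[\|Y^{-1/2}(Du-v_1-v_2)\|_2=\|\Omega^{-1/2}(\zeta_1+\zeta_2)\|_2\le C(\eps^2+\lambda).\]
By (\ref{eq:meanCS}), it follows that $\|\E(v_1+v_2)\|\le\mu+C(\eps^2+\lambda)$. Since $\E Y^{-1}\le C$, the vector $g=v_1+v_2-\E(v_1+v_2)$ has the stated properties.
\end{proof}

\subsection{Contraction of fluctuations}

\begin{lem}\label{lem:contract}
If $\eta=1$, then $\eps\le C\lambda$. For any $\eta\in(0,1]$, if $\eps\le1$, then
\[\eps\le C(\mu+\eps^2+\lambda).\]
\end{lem}
\begin{proof}
Fix $x$ and $u\in\cH_x$ with $\ip u{(\Im M)u}=1$, and let $\phi=Mu$. Then $\|u\|^2\le\upsilon$ and $1\le\|u\|\|\phi\|$, so $\upsilon^{-1}\le\|\phi\|^2\le\upsilon^3$. To bound $\eps$ we must bound, uniformly in $x$ and $u$, the quantity
\[\|Y^{-1/2}Du\|_2=\|\Omega^{-1/2}\Xi\phi\|_2.\]
Since $\Im M=M^*(-\Im M^{-1})M$, equation (\ref{eq:ward}) gives
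\begin{equation}\label{eq:flux}
\ip\phi{(\Omega_1^0+\Omega_2^0)\phi}\le1-(\eta-\lambda)\|\phi\|^2.
\end{equation}

Suppose first that $\eta=1$. The right side of (\ref{eq:flux}) is then at most $1-1/(2\upsilon)$. Apply Lemma \ref{lem:basic}(c) and (\ref{eq:Delta}) to $\Delta_1\phi+\Delta_2\phi$, and use $\Omega\ge1$ for $Q\phi$. This gives $\eps\le(1-1/(2\upsilon))^{1/2}\eps+C\lambda$. The first claim follows because $\eps$ is finite.

Now suppose $\eps\le1$, and put $\rho=\mu+\eps^2+\lambda$. Apply Lemma \ref{lem:flat} at $xi$ to the vector $T_{xi}^*\phi$, and call the result $g_i$. Set $p_i=T_{xi}g_i$ and $r_i=\Delta_i\phi-p_i$. Then $p_i$ depends only on the branch at $xi$, and by Lemma \ref{lem:basic}(b),
\[\E p_i=0,\qquad\|p_i\|_2\le C\eps,\qquad\|\Omega_i^{-1/2}r_i\|_2\le C\rho.\]
For $t\in(0,1)$, decompose
\begin{equation}\label{eq:swap}
\Xi\phi=\xi_1+\xi_2+\big[t(r_1+r_2)-Q\phi\big],\qquad\xi_i=(1-t)\Delta_i\phi+t\,p_{3-i}.
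\end{equation}
The bracket contributes at most $C\rho$ to $\|\Omega^{-1/2}\Xi\phi\|_2$. The vector $p_{3-i}$ is centered and independent of $(\Delta_i,\Omega_i)$, so the cross term vanishes when we expand the square:
\[\|\Omega_i^{-1/2}\xi_i\|_2^2=(1-t)^2\|\Omega_i^{-1/2}\Delta_i\phi\|_2^2+t^2\|\Omega_i^{-1/2}p_{3-i}\|_2^2
\le\eps^2\big[(1-t)^2\ip\phi{\Omega_i^0\phi}+Ct^2\big].\]
Summing over $i$ and using Lemma \ref{lem:basic}(c) and (\ref{eq:flux}), we obtain
\[\|\Omega^{-1/2}(\xi_1+\xi_2)\|_2^2\le\eps^2\big[(1-t)^2+C_1t^2+C\lambda\big]\]
for a constant $C_1$ independent of $t$. Choose $t=1/(1+C_1)$, so that $(1-t)^2+C_1t^2=1-t$. Since $\sqrt{1+s}\le1+s/2$ and $\eps\le1$, equation (\ref{eq:swap}) gives $\eps\le(1-t/2)\eps+C\rho$. This is the second claim.
\end{proof}

\subsection{Proof of Theorem \ref{thm:general}}\label{sec:boot}

By Lemma \ref{lem:contract} and (\ref{eq:stab}), there is $C_*\ge1$, depending only on $\upsilon$ and $L$, such that $\eps\le C_*\lambda$ at $\eta=1$, and $\eps\le C_*(\eps^2+\lambda)$ whenever $\eps\le1$. If $\lambda<1/(4C_*^2)$, the second statement excludes the value $\eps=2C_*\lambda$. By continuity, $\eps<2C_*\lambda<1$ for all $\eta\in(0,1]$. The bound on $\E Y_x^{-1}$ is then (\ref{eq:apriori}).

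Finally, let $\phi=Mw$. By (\ref{eq:ident}) and Lemma \ref{lem:basic}(a),
\[|\ip u{Dw}|\le\sum_{i=1,2}\|\Omega_{3-i}^{-1/2}u\|\,\|\Omega_i^{-1/2}\Delta_i\phi\|+\|\Omega_2^{-1/2}u\|\,\|\Omega_1^{-1/2}Q\phi\|.\]
In each product the two factors are independent. The first has second moment at most $C$, and the second has second moment at most $C\lambda^2$. Hence $\E|\ip u{Dw}|^2\le C\lambda^2$.\qed

\section{Analysis of the tessellation model}\label{sec:tess}

We now prove Theorem \ref{thm:tess}. By decreasing $c$ we may assume $q\ge16$.

\subsection{Decomposition into cells}

Add diagonals to the faces of $\cG$ to obtain a triangulation $\cG'$ of the plane. The condition on intersections of faces ensures that $\cG'$ is simple. Its degrees are finite and at least $q$. The added edges serve only to organize the vertices, and they do not enter $H$.

Fix a vertex $o$, and let $S_n$ be the set of vertices at distance $n$ from $o$ in $\cG'$. The following description is known (see \cite{BGK}); Appendix \ref{app:layers} gives a short proof.

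\begin{lem}\label{lem:layers}
For $n\ge1$, the set $S_n$ induces a cycle in $\cG'$. The $\cG'$-neighbors of $\alpha\in S_n$ in $S_{n+1}$ form an arc $F(\alpha)$. These arcs cover $S_{n+1}$ in the cyclic order of $S_n$. Consecutive arcs share one endpoint, and there are no other overlaps.
\end{lem}

Orient the cycles compatibly. In $\cG'$, a vertex $\alpha\ne o$ has at most two neighbors in the previous layer, two in its own layer, and two at the ends of $F(\alpha)$. So at least $q-6$ of its $\cG$-neighbors lie in the interior of $F(\alpha)$. Let $\alpha^*$ be a median of these neighbors, and call the others the \emph{successors} of $\alpha$. On each side of $\alpha^*$ there are between $q/2-4$ and $q/2+4$ successors.

For $o$, choose two $\cG$-neighbors $o_1,o_2$ that divide its other $\cG$-neighbors as evenly as possible between the two arcs of $S_1$. Call these other neighbors the successors of $o$. An edge from a vertex to one of its successors is a \emph{main edge}. Each vertex is a successor of at most one vertex, and it lies on at most $7$ edges of $\cG$ that are not main edges.

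\begin{lem}\label{lem:labels}
There is a labeling $\alpha\mapsto x(\alpha)\in\B$ with $x(o)=x(o_1)=x(o_2)=\emptyset$ and the following properties.
\begin{enumerate}[(a)]
\item The labels of adjacent vertices are equal, or one is a child of the other.
\item For $\alpha\ne o$ we have $x(\alpha^*)=x(\alpha)$. The interior vertices of $F(\alpha)$ on one side of $\alpha^*$ have label $x(\alpha)1$, and those on the other side have label $x(\alpha)2$. The two open arcs of $S_1$ between $o_1$ and $o_2$ have labels $1$ and $2$.
\end{enumerate}
\end{lem}
\begin{proof}
Along with $x(\alpha)$, we choose for each $\alpha\ne o$ an ordering $(\ell(\alpha),r(\alpha))$ of the two children of $x(\alpha)$. We maintain the following invariant: whenever $\beta$ immediately follows $\alpha$ in a layer, one of
\[\text{(i) }r(\alpha)=\ell(\beta),\qquad\text{(ii) }r(\alpha)=x(\beta),\qquad\text{(iii) }x(\alpha)=\ell(\beta)\]
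holds. Along an arc of vertices with a common label we always alternate the orderings, so that (i) holds within the arc. The ordering at one vertex of the arc may be prescribed freely.

In $S_1$, give label $1$ to the open arc from $o_1$ to $o_2$, and label $2$ to the other open arc. Set $r(o_1)=\ell(o_2)=1$ and $r(o_2)=\ell(o_1)=2$. The invariant holds.

Suppose $S_n$ has been treated. Each $\alpha^*$ inherits $x,\ell,r$ from $\alpha$. Let $\beta$ immediately follow $\alpha$ in $S_n$, and let $\gamma$ be the common endpoint of $F(\alpha)$ and $F(\beta)$. Give the nonempty open arcs $(\alpha^*,\gamma)$ and $(\gamma,\beta^*)$ the labels $r(\alpha)$ and $\ell(\beta)$, respectively. Then label $\gamma$ as follows.
\begin{itemize}
\item In case (i), put $x(\gamma)=r(\alpha)=\ell(\beta)$. All of $(\alpha^*,\beta^*)$ has one label.
\item In case (ii), put $x(\gamma)=r(\alpha)=x(\beta)$, and prescribe $r(\gamma)=\ell(\beta)$. Then $\gamma$ and the next vertex satisfy (ii).
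\item In case (iii), put $x(\gamma)=\ell(\beta)=x(\alpha)$, and prescribe $\ell(\gamma)=r(\alpha)$. Then the preceding vertex and $\gamma$ satisfy (iii).
\end{itemize}
In all cases, $\alpha^*$ and the next vertex satisfy (ii), while the vertex preceding $\beta^*$ and $\beta^*$ satisfy (iii). So the invariant holds in $S_{n+1}$.

Property (b) holds by construction. The invariant gives (a) for edges within a layer. For edges between layers, note that every label in $F(\alpha)$ is one of $x(\alpha),\ell(\alpha),r(\alpha)$.
\end{proof}

Define the cells $\cC_x=\{\alpha:x(\alpha)=x\}$, and let $\cG^x$ be the subgraph of $\cG$ induced on the vertices whose labels begin with $x$. The cell $\cC_\emptyset$ is infinite, since it is closed under $\alpha\mapsto\alpha^*$.

Let $\alpha\in\cC_x$ and $i,j\in\{1,2\}$. Among the successors of $\alpha$ with label $xi$, call all but the first and the last \emph{inner}. Let $P_{ij}(\alpha)$ be the set of vertices with label $xij$ that are successors of these inner successors.

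\begin{lem}\label{lem:separate}
For distinct $\alpha,\beta\in\cC_x$, no connected component of $\cG^{xij}$ meets both $P_{ij}(\alpha)$ and $P_{ij}(\beta)$.
\end{lem}
\begin{proof}
Let $\alpha\in S_n$, and let $a_0,b_0\in S_{n+1}$ be its first and last successors with label $xi$. Put $a_{k+1}=a_k^*$ and $b_{k+1}=b_k^*$. Let $U_\alpha$ be the union over $k\ge1$ of the open arcs $(a_k,b_k)\subset S_{n+1+k}$.

By Lemma \ref{lem:layers}, a vertex outside $U_\alpha$ that is adjacent to $U_\alpha$ lies in the closed arc $[a_0,b_0]$ or is one of the $a_k,b_k$. All these vertices have label $xi$, so none belongs to $\cG^{xij}$. Also $P_{ij}(\alpha)\subset(a_1,b_1)$. Hence a component of $\cG^{xij}$ that meets $P_{ij}(\alpha)$ is contained in $U_\alpha$. Its first layer is then $S_{n+2}$, and its vertices in that layer lie in $(a_1,b_1)$.

If the same component meets $P_{ij}(\beta)$, it follows that $\beta\in S_n$ and that the arcs $(a_1,b_1)$ of $\alpha$ and $\beta$ intersect. This is impossible, because their arcs $[a_0,b_0]$ are disjoint and the map $\gamma\mapsto\gamma^*$ preserves cyclic order.
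\end{proof}

\subsection{Stability of the mean}

Assume the potential is bounded, and fix $|E|\le2-\kappa$. Constants now depend only on $\kappa$. By Lemma \ref{lem:labels}(a), the operator $q^{-1/2}H$ has the form (\ref{eq:block}) with $\cH_x=\ell^2(\cC_x)$. The $B_x$ are independent because the cells are disjoint.

Let $T_y'$ be the part of $T_y$ coming from main edges. Then $T_y'T_y'^*$ is diagonal, with entries within $4/q$ of $1/2$. The adjacency operator of the edges that are not main edges has norm at most $7$. Therefore
\begin{equation}\label{eq:T}
T_y=T_y'+O(q^{-1/2}),\qquad T_yT_y^*=\tfrac12+O(q^{-1/2}),\qquad\|T_ye_\alpha\|^2\le8/q\quad(\alpha\in\cC_y).
\end{equation}
Main edges never lie within a cell, so $B_x=q^{-1/2}V|_{\cC_x}+O(q^{-1/2})$.

Take $M_x=m(z)$ for all $x$. For $\eta\in(0,1]$ we have $|m|\le1$ and $\Im m\ge1/C$. The defect is
\[Q_x=B_x+m\Big(1-\sum_iT_{xi}T_{xi}^*\Big).\]
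Thus, if $c$ is small enough, Assumption \ref{asp:general} holds with $\upsilon$ depending only on $\kappa$ and with $\lambda=C(1+\sigma)q^{-1/2}\ge q^{-1/2}$.

\begin{lem}\label{lem:tessstab}
Condition (\ref{eq:stab}) holds with $L$ depending only on $\kappa$.
\end{lem}
\begin{proof}
Suppose $\eps\le1$, and write $\delta=\eps^2+\lambda$. Recall that $\mu\le C$. Let $T_y''$ be the part of $T_y'$ coming from edges to inner successors, so that $\|T_y'-T_y''\|\le\sqrt{2/q}$. Applying Lemma \ref{lem:mean}(a) twice and then (\ref{eq:T}), we obtain
\[\E D_x=m^4\sum_{i,j}W_{ij}(\E D_{xij})W_{ij}^*+O(\delta),\qquad W_{ij}=T_{xi}''T_{xij}'.\]
The vector $W_{ij}^*e_\alpha$ is supported on $P_{ij}(\alpha)$. The entries of $D_{xij}=G_{xij}-m$ vanish between different components of $\cG^{xij}$. By Lemma \ref{lem:separate}, the sum over $i,j$ is therefore a diagonal operator. So $\E D_x$ is within $O(\delta)$ of a diagonal operator, and hence within $O(\delta)$ of its own diagonal part.

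By transitivity, the number
\[\theta=\E(q^{-1/2}H-z)^{-1}_{\alpha\alpha}-m\]
does not depend on $\alpha$. Lemma \ref{lem:mean}(b) and (\ref{eq:T}) show that every diagonal entry of $\E D_x$ equals $\theta+O(\eps^2+q^{-1})$. For $x=\emptyset$ it equals $\theta$ exactly, so $|\theta|\le\mu\le C$. We conclude that
\[\E D_x=\theta+O(\delta)\qquad\text{for all }x.\]
Substituting this into Lemma \ref{lem:mean}(a) and using (\ref{eq:T}) gives $(1-m^2)\theta=O(\delta)$. Since $|1-m^2|=|1-m||1+m|\ge(\Im m)^2$, we get $|\theta|\le C\delta$. Thus $\mu\le C\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tess}]
For small $c$, Theorem \ref{thm:general} applies. Taking $x=\emptyset$ and $u=w=e_o$ proves (a), since $o$ was arbitrary.

Let $R=(q^{-1/2}H-z)^{-1}$, and let $\Lambda\subset\cC_\emptyset$ be finite. Apply Lemma \ref{lem:basic}(b) with $T$ the restriction to $\Lambda$. This gives
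\begin{equation}\label{eq:mult}
\E\Tr(\Im R_\Lambda)^{-1}\le\sum_{\alpha\in\Lambda}\E\ip{e_\alpha}{Y_\emptyset^{-1}e_\alpha}\le C|\Lambda|.
\end{equation}
By Section \ref{sec:trunc}, both (a) and the bound on the left side of (\ref{eq:mult}) extend to unbounded potentials. Since $\cC_\emptyset$ is infinite, Lemma \ref{lem:ac} proves (b).
\end{proof}

\section{Analysis of the Kronecker sum}\label{sec:kron}

\begin{proof}[Proof of Theorem \ref{thm:kron}]
Assume the potential is bounded, and fix $E\in J$. Constants now depend only on $K$ and $\kappa$. Root $\T$ at the given vertex $t$, and give the root the label $\emptyset$. If a vertex has label $x$, give one of its children the label $x1$ and the others the label $x2$. Let $\T_x$ be the set of vertices with label $x$.

Then $H$ has the form (\ref{eq:block}) with $\cH_x=\ell^2(\T_x)\otimes\ell^2(\cF)$, and $B_x$ is $I\otimes A$ plus the potential on the cell. We have $T_{x1}T_{x1}^*=1$, while $T_{x2}T_{x2}^*$ equals $K-1$ for $x\ne\emptyset$ and $K$ for $x=\emptyset$.

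Take $M_x=I\otimes\Gamma$ for $x\ne\emptyset$, and $M_\emptyset=\Gamma_0$. By (\ref{eq:Gamma}),
\[\Gamma^{-1}=A-z-K\Gamma,\qquad\Gamma_0^{-1}=\Gamma^{-1}-\Gamma.\]
Since $\|A-E\|<2\sqrt K-\kappa$, both $\Gamma$ and $\Gamma_0$ have norm at most $C$ and imaginary part at least $1/C$. The defect $Q_x$ is exactly the potential on the cell. For small $c$, Assumption \ref{asp:general} therefore holds with $\lambda=\sigma$.

We verify (\ref{eq:stab}). Suppose $\eps\le1$. For $x\ne\emptyset$, the operator $H^x$ is a direct sum of identically distributed operators indexed by $\T_x$. Hence $\E D_x=I\otimes X$ for an operator $X$ that does not depend on $x$. Lemma \ref{lem:mean}(a) gives $X-K\Gamma X\Gamma=O(\eps^2+\lambda)$. Multiplying on the left by $-\Gamma^{-1}$, we get
\[P_1X+XP_2=Z,\qquad P_1=-\Gamma^{-1},\quad P_2=K\Gamma,\quad\|Z\|\le C(\eps^2+\lambda).\]
Both $P_1$ and $P_2$ have imaginary part at least $1/C$, so $\|e^{isP_1}\|,\|e^{isP_2}\|\le e^{-s/C}$ for $s\ge0$. Integrating the derivative of $e^{isP_1}Xe^{isP_2}$ gives
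\[X=-i\int_0^\infty e^{isP_1}Ze^{isP_2}\,ds.\]
Thus $\|X\|\le C(\eps^2+\lambda)$. Lemma \ref{lem:mean}(a) at the root gives the same bound for $\E D_\emptyset$, and (\ref{eq:stab}) follows.

Theorem \ref{thm:general} at $x=\emptyset$ now proves (a). It also gives (\ref{eq:mult}) for $R=(H-z)^{-1}$ and every finite $\Lambda\subset\{t\}\times\cF$. Section \ref{sec:trunc} removes the boundedness assumption, and Lemma \ref{lem:ac} proves (b).
\end{proof}

\appendix

\section{Layers of a triangulation}\label{app:layers}

\begin{proof}[Proof of Lemma \ref{lem:layers}]
We construct triangulated discs $\mathcal D_1\subset\mathcal D_2\subset\cdots$ and compatible simplicial maps $\pi:\mathcal D_n\to\cG'$ with two properties. First, $\pi$ is an isomorphism on the star of each interior vertex. Second, each boundary vertex $\alpha$ lies in two or three triangles, and these are mapped to consecutive triangles around $\pi(\alpha)$. Let $\mathcal D_1$ be the star of $o$.

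Given $\mathcal D_n$, attach a new triangle to each boundary edge. At each boundary vertex $\alpha$, fill the gap between its two new triangles with a fan, chosen so that $\alpha$ lies in $\deg\pi(\alpha)$ triangles in total. The fan has at least $q-5\ge2$ triangles. The result is a disc $\mathcal D_{n+1}$.

Extend $\pi$ by following the triangles of $\cG'$ around each $\pi(\alpha)$. The prescriptions from the two ends of a boundary edge agree, because the image of that edge lies in exactly two triangles. The apex of a triangle attached to a boundary edge lies in three triangles of $\mathcal D_{n+1}$, and every other new vertex lies in two. So both properties persist.

On the connected complex $\bigcup_n\mathcal D_n$, the map $\pi$ is an isomorphism on every star. It is therefore a covering of the plane, and hence an isomorphism. By construction $S_n$ is the boundary of $\mathcal D_n$, and $F(\alpha)$ is the outer boundary of the fan at $\alpha$. The assertions follow.
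\end{proof}

\end{document}
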